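\documentclass[12pt,leqno]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{teorema}{Theorem}[section]
\newtheorem{lemma}[teorema]{Lemma}
\newtheorem{propos}[teorema]{Proposition}
\newtheorem{corol}[teorema]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\O{\Omega}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\bd{{\rm b}}\def\oli{\overline}\def\p{\partial}
\def\g{\gamma}\def\k{\kappa}\def\o{\omega}

\title{Boundary problem for arbitrary spheres in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Bedford--Klingenberg and Kruzhilin, a generic $2$-sphere $S$ in the boundary of a strongly pseudoconvex domain $D\subset\C^2$ bounds a topological $3$-ball foliated by holomorphic discs.

We show that every such sphere of class $C^3$, whatever its complex points, bounds a unique Levi flat ball. This ball is of class $C^2$ in $D$ and $C^{1,\g}$ up to the boundary, and it is the holomorphic hull of $S$. In particular, the Dirichlet problem for the Levi equation on a strongly convex domain has a classical solution. The exponent $\g$ cannot be chosen independently of $S$.
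\end{abstract}

\maketitle

\section{Introduction}

The boundary problem for Levi flat hypersurfaces asks whether a compact submanifold $S\subset\C^n$ of real codimension $2$ bounds a real hypersurface $M$ foliated by complex ones, and how regular $M$ is. For $n=2$ it was solved near an elliptic complex point in \cite{Bi,KW}. Spheres in a strongly pseudoconvex boundary were filled in \cite{BG,Gr,El} when they have just two complex points, and in \cite{BK,Kr} when they have finitely many elliptic and hyperbolic points. For a graph over the boundary of a strongly convex domain no condition is needed: its hull is a continuous graph foliated by discs (cf. \cite{Sh1,ChS}), which is Lipschitz if the data are smooth (cf. \cite{ST}). Dolbeault, Tomassini and Zaitsev \cite{DTZ} used this result to fill graphs with two elliptic points for $n\ge3$, and asked about the regularity at these points. Their question was answered by Fang, Huang, Yin and Zhou \cite{FHYZ}.

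To our knowledge, two basic questions have remained open for $n=2$. The first is whether a sphere that is neither generic nor a graph can be filled at all. Its complex points may be degenerate and infinite in number (cf. \cite{Sh2}). The second is whether the filling is differentiable. Even for a generic graph the discs split at hyperbolic points, and the general results give only Lipschitz continuity across them.

This paper answers both questions. Let $D\subset\C^2$ be a bounded strongly pseudoconvex domain and $S\subset\bd D$ a $2$-sphere, both of class $C^3$. We prove (cf. Theorem~\ref{MAIN}, Corollary~\ref{GRAPH} and Proposition~\ref{SHARP}) that
\begin{itemize}
\item[i)] $S$ bounds a unique Levi flat $3$-ball $M$, which is its holomorphic hull;
\item[ii)] $M$ is of class $C^2$ in $D$, and of class $C^{1,\g}$ up to the boundary for some $\g>0$;
\item[iii)] no exponent $\g>0$ works for all $S$, even for smooth graphs over the unit sphere.
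\end{itemize}

We start from the fillings of \cite{BK,Kr} and prove estimates that do not see the type or the number of the complex points. The main observation is that the Levi polynomial at a complex point maps all the discs into a sector of opening less than $\pi$. Its powers are therefore barriers, and they control the first and second variations of the discs. The study of the first variation as a Riemann--Hilbert problem goes back to \cite{BG}. Rescaling near complex points is used in \cite{KW,FHYZ}, counting the crossings of a disc with arcs in $S$ is in the spirit of \cite{El}, and the identification of the hull rests on Oka's continuity argument. We do not determine the optimal interior regularity of $M$.

\section{Preliminaries}

We write $\Sigma$ for the set of complex points of $S$. An {\it attached curve} is a closed analytic subset $L\subset D$ of pure dimension $1$ with $\oli L\setminus L\subset S$. It is a {\it regular disc} if $\oli L$ is a $C^1$ embedded closed disc whose boundary $\bd L$ lies in $S\setminus\Sigma$. The hull $\widehat S$ is taken with respect to the functions holomorphic near $\oli D$. It is the polynomial hull when $\oli D$ is polynomially convex.

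\subsection{Known results}
Our starting point is the following theorem of \cite{BK,Kr} (see also the accounts in \cite{DG,GS}).

\begin{teorema}\label{BK}
Let $D$ and $S$ be smooth, and let all complex points of $S$ be elliptic or good hyperbolic. Then $S$ bounds a topological $3$-ball $M$, and $M\setminus S$ is a disjoint union of discs properly embedded in $D$, called leaves. Each point of $S\setminus\Sigma$ lies in the closure of exactly one leaf. All but finitely many leaves are regular discs. Near the closure of a regular leaf, $M$ is a smooth manifold with boundary on which the leaves are the level sets of a smooth submersion.
\end{teorema}

A hyperbolic point is good if near it $S$ is a quadric $w=|z|^2+\lambda\Re z^2$ with generic $\lambda>1$. This restriction is absent from \cite{Kr} and will be harmless here. Besides Bishop's compactness theorem for analytic sets \cite{Ch2} and Rossi's local maximum principle \cite{St}, we use two standard facts.
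\begin{itemize}
\item[a)] Let a holomorphic map of a half-disc be continuous up to the diameter and send it into a totally real surface of class $C^{2,1}$. Then it is $C^{2,1/2}$ on smaller half-discs, with bounds depending only on the surface and on the modulus of continuity \cite{Ch1,IS}.
\item[b)] Let the normal bundle of a regular disc $L$ have a nowhere vanishing section that is tangent to $S$ along $\bd L$. If $S^s$ is a $C^3$ deformation of $S$, there are holomorphic discs $L^s$ with boundary in $S^s$ that converge to $L$ in $C^1$ as $s\to0$ \cite{Be,Fo}.
\end{itemize}

\subsection{Admissible pairs and flat coordinates}
We describe a pair $(D,S)$ by two functions. Namely, $D=\{\psi>0\}$ with $-\psi$ strictly plurisubharmonic near $\oli D$, and $S=\{\psi=g=0\}$ with $g$ defined near $S$ and $d\psi\wedge dg\ne0$. Fix a pair $(D_0,S_0)$ of class $C^3$. A pair is {\it admissible} if $(\psi,g)$ lies in a fixed large closed ball of $C^{2,1}$ and in a small closed $C^2$ neighbourhood of $(\psi_0,g_0)$. These pairs form a compact set in the $C^2$ topology. Unless otherwise stated, the constants $c,C>0$, and those implied by $\approx$ and $O(\cdot)$, are uniform over all admissible pairs and all curves considered.

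Let $\k(p)$ be the norm of $d^c\psi|_{T_pS}$. This Lipschitz function vanishes exactly on $\Sigma$. We extend it to a nonnegative Lipschitz function on $\oli D$ and put
$$\ell=(\psi+\k^2)^{1/2}.$$

For $p\in S$ let $z=\xi+i\eta$ be the orthogonal projection onto the complex tangent line of $\bd D$ at $p$. Let $h$ be the Levi polynomial, so that $\psi(x)=\Re h(x)-\mathcal L(x-p)+O(|x-p|^3)$ with $\mathcal L$ a positive definite Hermitian form. Then $(z,h)$ are coordinates in a ball $B_p$ of small fixed radius, and there
\begin{equation}\label{LEVI}
\Re h\ge\psi+c|x-p|^2 .
\end{equation}

Suppose that $\k(p)$ is small. Then $S\cap B_p$ is a graph $h=F_0(z)$, and $\mu=\p\bar\p F_0(0)$ satisfies $\Re\mu\ge c$. Choose $w=u+iv=(h+a_1z+a_2z^2)/\mu$ so that the $2$-jet of the graph becomes real, and rotate $z$. We obtain {\it flat coordinates} at $p$, in which $S=\{w=F(z)\}$ with
$$F=Q+O(|z|^3),\qquad Q=|z|^2+\Re(bz+\lambda z^2).$$
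Here $\lambda\ge0$, $|b|\approx\k(p)$ and $a_1=O(\k(p))$. Up to the rotation, these coordinates are Lipschitz functions of $p$. On $S\cap B_p$ we have $\k\approx|F_{\bar z}|$, and $F_{z\bar z}$ is close to $1$. Hence, for every ball $B$ of radius $r$,
\begin{equation}\label{THIN}
{\rm area}\,(S\cap B\cap\{\k\le\delta\})\le C\delta r .
\end{equation}
A complex point with $\lambda\ne1$ is a nondegenerate zero of $F_{\bar z}$.

Call an admissible pair {\it generic} if it satisfies the hypotheses of Theorem~\ref{BK}. The pair $(D_0,S_0)$ is a limit of generic pairs. Indeed, after smoothing and a generic perturbation, all complex points are elliptic or hyperbolic with generic $\lambda$. In flat coordinates at each of them, apply the map $(z,w)\mapsto(z,w-\chi(z/\varepsilon,w/\varepsilon)(F-Q)(z))$, where $\chi$ is a cut-off function. As $\varepsilon\to0$ these maps are bounded in $C^3$, tend to the identity in $C^2$, and create no new complex points. The same construction applies to the spheres $\{\psi_0=0,\ g_0=s\}$ for small $s$.

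\subsection{Remarks about the maximum principle}
Let $K$ be the closure of the union of $S$ and all attached curves. When $\k(p)$ is small, set
$$N_p=(|z|^2+|w|+\k(p)^2)^{1/2},\qquad H_p=h+\k(p)^2 .$$

\begin{lemma}\label{SECTOR}
On $K$ we have ${\rm dist}(\cdot,S)\le C\psi$. There is $\g\in(0,1/2)$ such that on $K\cap B_p$, when $\k(p)$ is small,
$$\Re H_p^s\approx N_p^{2s}\quad(|s|\le1+\g),\qquad |v|\le CN_p^{2+2\g}.$$
\end{lemma}

\begin{proof}
If a $C^2$ function $\sigma$ vanishes on $S$, then $\sigma-C\psi$ is plurisubharmonic for large $C$, so $\sigma\le C\psi$ on $K$. Apply this to $\pm g$, cut off away from $S$, and to a nonnegative function vanishing exactly on $S$. This gives the first claim.

On $K\cap B_p$ it follows that $|w-F(z)|\le C\psi$. Together with \eqref{LEVI} this gives
\begin{equation}\label{PSI}
N_p^2\approx\psi+|z|^2+\k(p)^2,\qquad\psi=\Re\big(\mu(w-Q)\big)+O(N_p^3),
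\end{equation}
and $\Re H_p\approx|H_p|\approx N_p^2$. Thus $|\arg H_p|\le\pi/2-c$, which yields $\g$. Finally, on an attached curve $\pm v-C\Re H_p^{1+\g}$ is harmonic. For large $C$ it is nonpositive on $\bd B_p$, and also on $S$, where $v=O(|z|^3)$.
\end{proof}

We also note that $\ell(x)+|x-p|\le CN_p(x)$ and $N_p(x)\le C(\ell(x)+|x-p|)$ on $K\cap B_p$. Near parabolic points the sector can be made narrower.

\begin{lemma}\label{NARROW}
Suppose also that $|\lambda-1|\le1/200$, and put $G_p=w-z^2/100+C_1\k(p)^2$ with $C_1$ large. After shrinking $B_p$ and the bound on $\k(p)$, we have on $K\cap B_p$
$$\Re G_p^s\approx N_p^{2s}\quad(|s|\le2),\qquad|v|\le CN_p^3 .$$
\end{lemma}

\begin{proof}
By \eqref{PSI} and Lemma~\ref{SECTOR}, $u=Q+\psi/\Re\mu+O(N_p^{2+2\g})$. Hence, up to errors $O(N_p^{2+2\g})$,
$$\Re G_p\ge c\psi+\xi^2/2+\eta^2/400+\k(p)^2,\qquad|\Im G_p|\le|\xi\eta|/50 .$$
So $|G_p|\approx N_p^2$ and $|\arg G_p|\le\pi/8$. The bound on $v$ follows as before, with the barrier $\Re G_p^{3/2}$.
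\end{proof}

Only finitely many complex points of $S_0$ have $|\lambda-1|>1/400$. Let $U'$ be a union of small balls around them, and $U''$ a small neighbourhood of the other complex points, at positive distance from $U'$. We fix the class of admissible pairs so narrow that the following hold:
\begin{itemize}
\item for small $\ell_0$, the set $K\cap\{\ell\le\ell_0\}$ stays at a fixed distance from the complement of $U'\cup U''$;
\item each ball of $U'$ contains one complex point $q_i$, and $\ell\approx N_{q_i}$ on its intersection with $K$;
\item Lemma~\ref{NARROW} applies at all $p\in S\cap U''$.
\end{itemize}
Put $\g(p)=\g$ on $U'$, $\g(p)=1/2$ elsewhere, and $m(x)=\ell(x)^{2\g(x)}$. The two lemmas then say that
\begin{equation}\label{FLAT}
|v|\le CN_p^{2+2\g(p)}\quad\text{on }K\cap B_p .
\end{equation}

\begin{lemma}\label{BARRIER}
For $t=0$ and $t=\g$ there is a continuous function $\Psi_t\approx m\ell^{-2-t}$ on $K\setminus\Sigma$ that is superharmonic on every attached curve. Consequently, if $e$ is harmonic on an attached curve, $|e|\le Cm\ell^{-2}$, and $e$ tends to $0$ at the points of $S\setminus\Sigma$, then $e=0$.
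\end{lemma}

\begin{proof}
Let $\chi_p$ be a cut-off function in $B_p$, equal to $1$ on the ball of half the radius. Set
$$\Psi_t=\sum_i\chi_{q_i}\Re H_{q_i}^{\g-1-t/2}+\int_{S\cap U''}\chi_p\,\k(p)^{1-t}\Re G_p^{-2}\,dA(p)+C(1+\psi).$$
The cut-offs contribute a bounded Laplacian along any curve, which is absorbed by $C\psi$. The sum has the required size in $U'$ and is bounded elsewhere. The integral at $x$ is at most
$$C\int_S(\ell(x)+|x-p|)^{-3-t}dA(p)\le C\ell(x)^{-1-t},$$
and it is bounded in $U'$. For the lower bound, let $x\in U''$ with $\ell(x)$ small. By \eqref{THIN}, the points $p$ with $|p-x|\le\ell(x)$ and $\k(p)\ge c\ell(x)$ have area at least $c\ell(x)^2$, and for them $N_p(x)\approx\ell(x)$. For the last claim, apply the maximum principle to $\pm e-\varepsilon\Psi_\g$.
\end{proof}

\section{The case of an arbitrary sphere}

This section is devoted to the following result.

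\begin{teorema}\label{MAIN}
Let $D\subset\C^2$ be a bounded strongly pseudoconvex domain with boundary of class $C^3$, and $S\subset\bd D$ an embedded $2$-sphere of class $C^3$. Then $S$ is the boundary of a $3$-ball $M\subset\oli D$ with these properties:
\begin{enumerate}
\item[(i)] $M$ is of class $C^{1,\g}$ up to the boundary for some $\g>0$ and is transversal to $\bd D$, and $M\setminus S$ is a Levi flat hypersurface of class $C^2$;
\item[(ii)] the leaves of $M$ are discs properly embedded in $D$, and those that are not regular meet each transversal in a set of measure zero;
\item[(iii)] $M=\widehat S$, and $M$ is the only compact Levi flat hypersurface in $\oli D$ with boundary $S$.
\end{enumerate}
\end{teorema}

We shall obtain $M$ as a limit of fillings of generic pairs. We first estimate a single disc, and then the family to which it belongs.

\subsection{Behaviour of the discs near $S$}
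Let $L$ be a regular disc attached to an admissible sphere. Orient $S$, and let $R\subset S$ be the disc with oriented boundary $\bd L$. Since $L-R$ is a cycle, Stokes' theorem gives ${\rm area}\,(L)\le C$.

There is a local version of this remark. Put $h_a=h-az$ in $B_p$, with $|a|$ small. By \eqref{LEVI}, $h_a$ is proper from $\oli D\cap B_p$ over a fixed small disc around $0$, and it omits some values in that disc. So its degree on $L-R$ is zero there. For almost every small $\zeta$ we get
\begin{equation}\label{DEG}
\#\big(L\cap B_p\cap\{h_a=\zeta\}\big)=\deg(h_a|_{R\cap B_p},\zeta).
\end{equation}

\begin{lemma}\label{REAL}
Let $p\in S\setminus\Sigma$ and $r=\k(p)$, and use the coordinates $(\tilde z,\tilde h)=(z/r,h/r^2)$ in $B_p$. There is $c>0$ with the following property. If $\oli L$ meets $\{|\tilde h|\le c^2\}$, then its part over the square $|\Re\tilde h|,|\Im\tilde h|<c$ is a single graph $\tilde z=U(\tilde h)$ over a region $\{\Re\tilde h\ge k(\Im\tilde h)\}$. The functions $U$ and $k$ are uniformly bounded in $C^{2,1/2}$.
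\end{lemma}

\begin{proof}
Let $|a|\le c_1r$, with $c_1$ small. By \eqref{LEVI}, the points of $\oli D\cap B_p$ where $|h_a|<c_1^2r^2$ lie within $Cc_1r$ of $p$. In a slightly larger part of $S$, the differential of $\Im h_a|_S$ has size $\approx r$. So its level sets are arcs of curvature $O(1/r)$. On $S$ we have $\Re h_a=\mathcal L(x-p)-\Re(az)+O(|x-p|^3)$. The second derivative of $\Re h_a$ along these arcs is therefore $2\mathcal L(\dot x)+O(c_1)>0$.

Hence a regular value $\zeta$ with $|\zeta|<c_1^2r^2$ has at most two preimages in $S\cap B_p$, and two preimages have opposite signs. By \eqref{DEG} and the open mapping theorem, $h_a$ is injective on $L\cap B_p\cap\{|h_a|<c_1^2r^2\}$.

This holds for all $|a|\le c_1r$. So for $c\ll c_1^2$ the part of $L$ over the square of twice the size is the graph of a function $U$ with Lipschitz constant $1/c_1$. Moreover $|U|\le Cc/c_1$. Extend $U$ to that square with comparable bounds. Then $r^{-2}\psi(U(\tilde h),\tilde h)-\Re\tilde h$ is much smaller than $c$ and has a small Lipschitz constant. Thus $\{\psi(U(\tilde h),\tilde h)>0\}$ is the region to the right of a Lipschitz curve near the imaginary axis. The projection of $L$ is open and closed in this region, so it is the whole region.

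A conformal map of a half-disc onto this region is uniformly H\"older. The rescaled surface $S$ is uniformly totally real and bounded in $C^{2,1}$. By a), the resulting parametrization of $L$ is bounded in $C^{2,1/2}$ on smaller half-discs. Its derivative is bounded below along the diameter, by the Hopf lemma applied to $\psi$.
\end{proof}

\begin{lemma}\label{BLOW}
Let $L_j$ be regular discs attached to admissible spheres $S_j$. Let $p_j\in S_j$ and $r_j\to0$, with $\k(p_j)\le Cr_j$. Use the rescaled flat coordinates $(z/r_j,w/r_j^2)$ at $p_j$. Along a subsequence, $S_j$ converges to a quadric $\{w=Q(z)\}$, and $L_j$ converges with multiplicity one to a locally finite union of components of sets $\{w=t,\ Q(z)<t\}$, $t\in\R$. The convergence is in $C^2$ up to the boundary, except at the points of the quadric where $dQ=0$.
\end{lemma}

\begin{proof}
Write $r=r_j$ and let $a=0$ or $a=r$. On $S_j\cap\{|h_a|<Tr^2\}$ both $|x-p_j|$ and $|dh_a|_{S_j}|$ are at most $C_Tr$. Integrating \eqref{DEG} in $\zeta$ gives
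\begin{equation}\label{AREA}
\int_{L_j\cap B_{p_j}\cap\{|h_a|<Tr^2\}}|dh_a|^2\,dA\le C_Tr^4 .
\end{equation}
So the rescaled discs have locally bounded area. A subsequence converges to an analytic curve in $\{\Re(\mu(w-Q))>0\}$, which lies in $\{v=0\}$ by \eqref{FLAT}. Thus $w$ is a real constant on each of its components.

Since $\Delta Q>0$, every component of $\{Q<t\}$ has boundary points where $dQ\ne0$. Near such points $\k\approx r$ and Lemma~\ref{REAL} applies. It gives multiplicity one and convergence up to the boundary. In the interior, convergence with multiplicity one to a smooth curve is smooth.
\end{proof}

Apply this with $r=\ell(x)$ and $p$ a point of $S$ nearest to $x\in\oli L$. We see that $L$ is a single, nearly horizontal sheet around $x$ at scale $\ell(x)$, whenever $\ell(x)$ is small. Moving along the $\xi$-axis in the direction in which $Q$ increases, we also see that $x$ is joined to $\bd L$ by a path in $\oli L$ of length $O(\ell(x))$ on which $\ell\approx\ell(x)$.

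\subsection{Compactness}

\begin{lemma}\label{COMP}
Let $L_j$ be regular discs for admissible pairs converging to $(D,S)$. A subsequence converges to a smooth, possibly empty, attached curve. The convergence has multiplicity one and is in $C^2$ up to the boundary on compact subsets of $\oli D\setminus\Sigma$. Every component of the limit is a disc with boundary points in $S\setminus\Sigma$.
\end{lemma}

\begin{proof}
The area bound gives an analytic limit. Each irreducible component comes arbitrarily close to $S$. By the two lemmas and the remarks above, it has multiplicity one and has boundary points in $S\setminus\Sigma$, near which the convergence is as claimed.

Suppose that the limit is singular at the centre of a small ball $B\subset D$. Then $L_j\cap B$ is a smoothing of a reduced plane curve singularity, so it has positive first Betti number \cite{Mi}. But the components of $L_j\cap B$ are simply connected by the maximum principle. So the limit is smooth. Finally, a loop in the limit is approximated by loops in $L_j$. These bound subdiscs on which $\psi$ is bounded below, so the loop is contractible.
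\end{proof}

Write $[\,\cdot\,]$ for the H\"older seminorm of exponent $1/2$.

\begin{corol}\label{BOX}
Let $x\in\oli L$, $\ell=\ell(x)$ and $m=m(x)$. In a {\rm box} $\{|z-z(x)|<c\ell,\ |w-w(x)|<c\ell^2\}$, the set $\oli L$ is a single graph $w=\phi(z)$. The projection of $\bd L$ is uniformly $C^{2,1/2}$ at scale $\ell$, and
\begin{equation}\label{PHI}
|\phi'|\le C\ell m,\qquad|\phi''|\le Cm,\qquad[\phi'']\le Cm\ell^{-1/2}.
\end{equation}
If $\ell\le\ell_0$, the box is called {\rm thin}, and $(z,w)$ are flat coordinates at a nearest point of $S$. Otherwise they are affine coordinates in which $S$, if it meets the box, is a graph $w=F(z)$ with $|F_{\bar z}|\ge c$.
\end{corol}

\begin{proof}
The single graph and its uniform bounds follow by contradiction from Lemmas~\ref{REAL}, \ref{BLOW} and \ref{COMP}. In a thin box, $\Im\phi$ is harmonic and is $O(\ell^2m)$ by \eqref{FLAT}. Its boundary values $\Im F$ are $O(\ell^3)$ in the $C^{2,1/2}$ norm at scale $\ell$. Schauder estimates in a smaller box give \eqref{PHI}.
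\end{proof}

In particular $|\nabla\psi|\le C\ell$ along $L$. So $\ell$ is Lipschitz on $L$, and the distance from $x$ to $\bd L$ in $L$ is at least $c\psi/\ell$.

\begin{lemma}\label{SUM}
The disc $\oli L$ can be covered by boxes with centres $x_k$ such that $\sum_k m(x_k)\le C$.
\end{lemma}

\begin{proof}
By the Vitali covering argument it suffices to bound $\int_Lm\ell^{-2}dA$. Where $\ell$ is bounded below, use the area bound. In a ball of $U'$, the part of $L$ where $\ell\approx r$ has area $O(r^2)$ by \eqref{AREA}. It contributes $O(r^{2\g})$, and we sum over dyadic $r$.

The rest is covered by a bounded number of small charts in $U''$, each with fixed flat coordinates. By Fubini's theorem it is enough to bound $\int\ell^{-1}d\xi$ over each slice $L\cap\{\eta=\eta_0\}$. In such a chart $L$ is locally a graph with $\phi'$ and $\phi''$ small, by \eqref{PHI}. Hence $-C\le\p_\xi^2\psi\le-c$ along $L$. In a slightly larger chart, each arc of the slice therefore has both ends on $\bd L$ and contributes at most $\int\psi^{-1/2}d\xi\le C$.

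Let $p$ minimize $\k$ on the curve $\Gamma=S\cap\{\eta=\eta_0\}$ in the larger chart. Consider a point of $\bd L\cap\Gamma$ with $r=|\xi-\xi(p)|\ge T\k(p)$. Apply Lemma~\ref{BLOW} at $p$ with this $r$. As $T\to\infty$ and the chart shrinks, the limit $Q$ has no linear term, and $\Gamma$ tends to the $\xi$-axis. So for a large $T$ and small charts, the crossing is transversal and $L$ lies over the side of $\Gamma$ that contains $p$. A Jordan curve in a sphere cannot cross an arc twice in succession in the same direction. Hence there is at most one such crossing on each side of $p$.

Thus all but two arcs have both ends in $\{|\xi-\xi(p)|\le T\k(p)\}$. On these arcs $N_p\approx\ell\approx\k(p)$. By \eqref{AREA} they are covered by a bounded number of boxes, so their total contribution is bounded.
\end{proof}

\subsection{Variation of the discs}
Let now $L$ be a regular leaf of the filling $M$ of a generic pair, and $\tau$ a real submersion defining the leaves near $\oli L$. It is a CR function, so it has an extension whose $\bar\p$ vanishes to infinite order on $M$. The $(1,0)$-form $\o=\p\tau$ and the holomorphic Hessian $\tau''$ of this extension are holomorphic along $L$. We have $TM=\ker\Im\o$, and the second fundamental form of $M$ is $\pm\Im\tau''/|\o|$. In a box $\o=\tau_w(dw-\phi'dz)$, and a prime will denote the $z$-derivative along $L$.

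The function $\tau(z,F(z))$ is real. Comparing its first derivatives gives, on $\bd L$,
\begin{equation}\label{BC1}
\tau_wF_{\bar z}=\oli{\tau_w(F_z-\phi')} .
\end{equation}
Its $\p\bar\p$-derivative is $\tau_wF_{z\bar z}+(\tau_w)'F_{\bar z}+\tau_{ww}(F_z-\phi')F_{\bar z}$, which is also real. With \eqref{BC1} this gives, on $\bd L$,
\begin{equation}\label{BC2}
|\tau_wF_{\bar z}|^2\,\Im\frac{\tau_{ww}}{\tau_w^2}=-\Im\big(\tau_wF_{z\bar z}+(\tau_w)'F_{\bar z}\big).
\end{equation}

Near $S$ take a vector field $Y$, bounded in $C^{1,1}$, with $Y\psi=0$ and $Yg=1$. Since $|g|\le A\psi$ on $K$ for a uniform $A$, along $\bd L$ we have $TM=TS+TL=\ker(dg-q\,d\psi)$ with $|q|\le A$. Hence $|\Im\o(Y)|\ge c|\o|$ on $\bd L$, and we choose the sign of $\tau$ so that $\Im\o(Y)>0$ there. At a complex point, $dw(Y)$ is a real multiple of $i\bar\mu$ of size $\approx1$. In particular $|dv(Y)|\ge c$ in thin boxes.

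\begin{lemma}\label{FIELD}
There is $s_0>0$ such that $Y|_{\{\psi\le s_0/2\}}$ extends to a vector field, bounded in $C^{1,1}$, that is uniformly transversal to $\oli L$.
\end{lemma}

\begin{proof}
If $s_0$ is small, $Y$ is uniformly transversal to $L$ on $\{\psi\le s_0\}$. In thin boxes this follows from \eqref{PHI}, and in the others by continuity from $\bd L$.

Moreover, an orbit of $Y$ meets $L\cap\{\psi\le s_0\}$ at most once. Indeed, two such points are at distance $O(\psi)$. If $\ell$ is small, they are even at distance $O(\ell^2m)$, by \eqref{FLAT} and $|dv(Y)|\ge c$. In either case they lie close together in one box, and so they coincide.

Let $s\in(s_0/2,s_0)$ be a regular value of $\psi|_L$, and $L'$ a component of $L\cap\{\psi>s\}$. Push $L'$ to a surface $L''$ along a generic normal field that equals $Y$ near $\bd L'$. Close up $L''$ to a cycle by moving its boundary along $Y$ to the sphere $\{\psi=s,\ g=2As\}$ and adding a chain in that sphere. Close up $L'$ in the same way, using $-Y$ and $\{\psi=s,\ g=-2As\}$. The added chains lie in $\{\psi=s\}$ and are disjoint. Two cycles in $\C^2$ have intersection number zero, so $L'\cdot L''=0$. Hence $Y$ extends to $L'$ as a transversal field.

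The bounds are uniform by Lemma~\ref{COMP}. For a convergent sequence of discs, choose $s$ regular for the limit; then one extension serves for all large indices.
\end{proof}

We denote this extension again by $Y$, and put $Z=-iY$. Multiplying $\tau$ by a positive constant, we assume that $|\o|=1$ at some point of $\oli L$.

\begin{propos}\label{FIRST}
We have $|\o|\approx1$ on $\oli L$, and $|\Im\o(Y)|\ge c$ where $\psi\le c$. In every box
\begin{equation}\label{TAU}
|(\tau_w)'|\le Cm\ell^{-1},\qquad[(\tau_w)']\le Cm\ell^{-3/2},
\end{equation}
and in thin boxes $|\Im\tau_w|\le Cm$.
\end{propos}

\begin{proof}
Let $\theta$ be the continuous branch of $\arg\o(Z)$ on $\oli L$ with $|\theta|\le\pi/2-c$ on $\bd L$. In a box
$$\theta=\arg\tau_w+\arg\big(dw(Z)-\phi'dz(Z)\big).$$
The first term is harmonic. The second has bounded Laplacian, since $\phi''$ is bounded. Hence
\begin{equation}\label{THETA}
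|\theta|\le\pi/2-c+C\psi\quad\text{on }\oli L .
\end{equation}

In a thin box $\oli{F_z}=F_{\bar z}+O(\ell^2)$, and $|F_{\bar z}|\approx\ell$ on $\bd L$. By \eqref{BC1} and \eqref{PHI},
\begin{equation}\label{ARG}
\tau_w/\oli{\tau_w}=1+O(m)\quad\text{on }\bd L,
\end{equation}
in the $C^{1,1/2}$ norm at scale $\ell$.

Now fix $p$ with $\k(p)$ small, and use the flat coordinates at $p$ in a small ball of fixed radius. Choose the sign so that $|\arg(\pm dw(Z))|\le\pi/2-c$ there. The formula for $\theta$ defines a branch $\vartheta$ of $\arg(\pm\tau_w)$. It is harmonic and uniformly bounded, and $|\vartheta|\le\pi-c$ on $\bd L$. Flat coordinates are Lipschitz in their centre. So \eqref{ARG}, applied at each point of $\bd L$, gives $\vartheta\in\pi\mathbb Z+O(N_p^{2\g(p)})$ on $\bd L$. Hence $\vartheta=O(N_p^{2\g(p)})$ on $\bd L$. The barrier $\Re H_p^{\g(p)}$ extends this estimate to $L$.

After decreasing $\ell_0$, we thus have $\vartheta=O(m)$ in thin boxes. Schauder estimates and \eqref{ARG} give \eqref{TAU} with $\log\tau_w$ in place of $\tau_w$. In the other boxes $m\approx\ell\approx1$, and the same follows from \eqref{THETA} and \eqref{BC1}. Therefore $\log|\o|$ oscillates by $O(m)$ in each box. As $L$ is connected, Lemma~\ref{SUM} gives $|\o|\approx1$. All the assertions follow, the second one from \eqref{THETA}.
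\end{proof}

\begin{propos}\label{SECOND}
Along $L$, the second fundamental form of $M$ is bounded by $Cm\ell^{-2}\le C\psi^{\g-1}$. The same bound holds for $\Im(\tau_{ww}/\tau_w^2)$ in every box.
\end{propos}

\begin{proof}
Put $E=\tau''(Z,Z)/\o(Z)^2$. In a box, decompose $Z$ along $\p_w$ and the tangent vector $\p_z+\phi'\p_w$. We find $E=\tau_{ww}/\tau_w^2+E_1$, where $E_1$ is a linear combination of the holomorphic functions
$$(\tau_w)'/\tau_w^2,\qquad\phi''/\tau_w,\qquad1/\tau_w .$$
The coefficients are bounded, together with their gradients and Laplacians. So $|E_1|\le Cm/\ell$. Apply the Cauchy estimates on discs of radius $c\psi/\ell$ to the seminorms in \eqref{PHI} and \eqref{TAU}. They give $|(\tau_w)''|+|\phi'''|\le Cm\ell^{-1}\psi^{-1/2}$, and therefore
$$|\Delta E|\le Cm\ell^{-1}\psi^{-1/2}\le C\psi^{\g-1}\le-C'\Delta\psi^\g .$$

The right side of \eqref{BC2} is $O(m)$. In a thin box this follows from Proposition~\ref{FIRST} and $F_{z\bar z}=1+O(\ell)$, and in the other boxes it is clear. Hence $|\Im E|\le Cm\ell^{-2}$ on $\bd L$. By the maximum principle and Lemma~\ref{BARRIER},
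$$|\Im E|\le C(\Psi_0+\psi^\g)\le Cm\ell^{-2}\quad\text{on }L .$$

Finally, $TM$ is spanned over $\R$ by $TL$ and $X=Z/\o(Z)$, and $\Im\tau''(X,X)=\Im E$. For a unit vector $T$ tangent to $L$, the form $\tau''(T,\cdot)$ is the derivative of $\o$ along $T$, which is $O(m/\ell)$.
\end{proof}

\begin{propos}\label{LIMIT}
Let $L_j$ be regular leaves of fillings $M_j$ of generic pairs converging to $(D,S)$, and let $L$ be a component of $\lim L_j$. Along a subsequence, the forms $\o_j$ converge locally uniformly on $\oli L\setminus\Sigma$, and the second fundamental forms of $M_j$ converge locally uniformly on $L$. The limits depend only on $L$ and $S$, the first one up to a real factor.
\end{propos}

\begin{proof}
By \eqref{TAU}, a subsequence of $\o_j$ converges in $C^1$ in each box. The harmonic functions $\Im(\tau_{ww}/\tau_w^2)$ are bounded in each box, and by \eqref{BC2} their boundary values are uniformly H\"older. So they too converge up to the boundary, along a subsequence.

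Consider two such limits on $L$, with forms $\o$ and $\tilde\o$. The quotient $\tilde\o/\o$ is holomorphic and bounded, and it is real on $\bd L\setminus\Sigma$. By Lemma~\ref{BARRIER} it is a real constant, which we normalize to be $1$.

Under a change of coordinates, $\tau_{ww}/\tau_w^2$ changes by a term that depends only on $\o$ and $L$. So the difference of the two limits of $\Im(\tau_{ww}/\tau_w^2)$ is a well defined harmonic function $e$ on $L$. It vanishes on $\bd L\setminus\Sigma$ by \eqref{BC2}, and $|e|\le Cm\ell^{-2}$. By Lemma~\ref{BARRIER} again, $e=0$. These data determine the second fundamental form.
\end{proof}

\subsection{Regularity}

\begin{propos}\label{REG}
Let $M_j$ be fillings of generic pairs converging to $(D,S)$. A subsequence converges, in $C^1$ up to the boundary and locally in $C^2$ in $D$, to a $3$-ball $M$ with boundary $S$ that satisfies {\rm(i)} and {\rm(ii)} of Theorem~{\rm\ref{MAIN}}. The foliation of $M$ extends to $M\setminus\Sigma$, and all bounds are uniform.
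\end{propos}

\begin{proof}
We use repeatedly Hurwitz's theorem: if two sequences of curves are termwise disjoint or equal, then limit components that meet must coincide. In a fixed filling the regular leaves are dense. It follows that its leaves are exactly the components of limits of regular leaves. So Lemma~\ref{REAL} and Corollary~\ref{BOX} hold for all leaves, and the leaf through a totally real point depends continuously on that point.

\smallskip
{\it Step 1: the interior.} Suppose that points $x_j\in M_j$ tend to $x\in D$. We may take them on regular leaves $L_j$ that converge. Let $L$ be the component of the limit through $x$. Any other sequence of leaves of $M_j$ with points tending to $x$ also converges to $L$ near $x$. By Proposition~\ref{LIMIT}, the tangent planes and second fundamental forms along regular leaves are therefore equicontinuous on compact subsets of $D$, uniformly over all generic pairs.

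Take $p\in\bd L\setminus\Sigma$. Let $\sigma_j(t)$ be arcs in $S_j$, parametrized by length, that converge to the arc $S\cap\{\Im h=0\}$ through $p=\lim\sigma_j(0)$. By Lemma~\ref{REAL}, each leaf passing close to $p$ crosses $\sigma_j$ once, at an angle bounded below. Let $L_{j,t}$ be the leaf through $\sigma_j(t)$. For each $j$ it is regular except for finitely many $t$.

For regular $t$ take $\tau=t$. Then $|\o|\approx1$ on all of $L_{j,t}$ by Proposition~\ref{FIRST}, with constants that now depend on $p$. In a box the family is given by $w=\phi_j(z,t)$, with
$$\p_t\phi_j=1/\tau_w .$$
So the leaves move with bounded speed, and they are continuous across the exceptional values of $t$. Cover a path from $p$ to $x$ in $\oli L\setminus\Sigma$ by finitely many boxes. We obtain $\delta>0$ such that, for $|t|<\delta$ and large $j$, the leaf $L_{j,t}$ follows this path.

By Proposition~\ref{LIMIT}, $\p_t\phi_j$ extends continuously across the exceptional values, and it tends to a nonzero limit as $j\to\infty$, $t\to0$ and $z\to z(x)$. Hence the map $(z,t)\mapsto(z,\phi_j(z,t))$ is a $C^1$ embedding of a neighbourhood of fixed size.

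Its image contains all points of $M_j$ in a fixed neighbourhood of $x$. Indeed, a leaf through a point near $x$ follows $L$ back to $p$. So it is one of the $L_{j,t}$ with $t$ small, and it has only one sheet in the box. Thus $M_j$ is a single $C^1$ graph near $x$. The second derivatives of this graph are bounded and equicontinuous off finitely many leaves. So it is of class $C^2$, with equicontinuous second derivatives. By compactness, this description is uniform over all generic pairs on compact subsets of $D$.

\smallskip
{\it Step 2: the boundary.} By Proposition~\ref{FIRST}, $Y$ is uniformly transversal to $M_j$ on $\{0<\psi\le s_1\}$ for a uniform $s_1>0$. Since $|g|\le A\psi$, the projection along $Y$ from this part of $M_j$ to $\{g=0,\ 0<\psi\le s_1\}$ is a covering. It has one sheet, as one sees near the boundary of a regular leaf.

Use uniformly $C^{1,1}$ coordinates $(y,\psi,g)$, where $y\in S_j$ is constant along $Y$. Then $M_j$ is a graph $g=\Gamma_j(y,\psi)$, and Proposition~\ref{SECOND} gives
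$$|\nabla\Gamma_j|\le C,\qquad|\nabla^2\Gamma_j|\le C\psi^{\g-1}.$$
By the Hardy--Littlewood lemma, the $\Gamma_j$ are bounded in $C^{1,\g}$ up to $\psi=0$.

The Arzel\`a--Ascoli theorem now gives the limit $M$ and property (i). As $M$ is $C^1$-close to $M_j$, it is a ball. Its leaves are components of limits of regular leaves, so they are properly embedded discs by Lemma~\ref{COMP}. The first integrals $t$ of Step 1 converge, also near totally real boundary points. So the foliation extends to $M\setminus\Sigma$, and the holonomy along any leaf has derivative $\approx1$.

\smallskip
{\it Step 3: almost every leaf is regular.} A leaf whose closure avoids $\Sigma$ is regular, by Lemma~\ref{COMP}. Let $\Lambda\subset M\setminus S$ be a short transversal. It meets each leaf at most once, by Corollary~\ref{BOX}. Let $T\subset\Lambda$ be the set of points whose leaves accumulate at $\Sigma$.

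For small $r$, each of these leaves contains a point where $\ell=r$. So it has area at least $cr^2$ in $\{\ell\le2r\}$. On the other hand, $M\cap\{\ell\le2r\}$ has volume $O(r^3)$, by Step 2 and \eqref{THIN}. The coarea formula and the bound on the holonomy give $r^2|T|\le Cr^3$. Hence $|T|=0$.
\end{proof}

\subsection{$M$ is the hull of $S$}
We call a ball obtained in Proposition~\ref{REG} a {\it limit filling}.

\begin{lemma}\label{OKA}
Let $S,S'\subset\bd D$ be disjoint admissible spheres and $M'$ a limit filling of $S'$. Then $M'\cap\widehat S=\varnothing$.
\end{lemma}

\begin{proof}
Since $\widehat S\cap\bd D=S$, the set $M'\cap\widehat S$ is compact in $D$. We first show that if a leaf $L$ meets $\widehat S$, then so do all nearby leaves. Take a disc $\Delta\Subset L$ containing $L\cap\widehat S$. Choose holomorphic coordinates near $\oli\Delta$ in which $L=\{w=0\}$ and $\widehat S$ avoids $\bd\Delta\times\{|w|\le\varepsilon\}$. Suppose that leaves $w=\phi_k(z)$, with $\phi_k\to0$, avoid $\widehat S$. Then the functions $1/(w-\phi_k)$ violate the local maximum principle on $\widehat S\cap(\oli\Delta\times\{|w|\le\varepsilon\})$.

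Assume now that $M'\cap\widehat S\ne\varnothing$. By (ii), some regular leaves meet $\widehat S$. Choose a sequence $L_k$ of them along which the area of the region $R_k\subset S'$ bounded by $\bd L_k$ tends to its infimum. We may assume that points of $L_k\cap\widehat S$ converge to a point of a leaf $L$.

Take a totally real point $p\in\bd L$. Near $p$, the curves $\bd L_k$ converge to $\bd L$. Choose a regular leaf $L'$ that meets $\widehat S$ and whose boundary passes near $p$, strictly to the left of $\bd L$. For large $k$, the region $R'$ bounded by $\bd L'$ lies in $R_k$, and $R_k\setminus R'$ contains a fixed strip near $p$. So the area of $R'$ is less than the infimum, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Take $(D_0,S_0)=(D,S)$. Proposition~\ref{REG} gives a limit filling $M$ with properties (i) and (ii). It remains to prove (iii). For small $s$ let $S^s=\{\psi=0,\ g=s\}$, and let $M^s$ be a limit filling of $S^s$.

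We claim that any limit filling $\widetilde M$ of $S$ equals $M$. Let $L$ be a regular leaf of $M$. It carries a nowhere vanishing conormal form $\o$ that is real on $TS$. So by b) it is a limit of discs $L^s$ attached to $S^s$. These lie in the hull of $S^s$, hence they avoid $\widetilde M$ by Lemma~\ref{OKA}. Near a point of $\bd L$, the discs $L^s$ and $L^{-s}$ lie on opposite sides of $\widetilde M$. Letting $s\to0$, we find that an open part of $L$ lies in $\widetilde M$. So $L$ is a leaf of $\widetilde M$. Regular leaves are dense, whence $M\subset\widetilde M$, and the claim follows by symmetry. By the uniform bounds and a diagonal argument, $M^s\to M$ as $s\to0$.

For small $s>0$, Lemma~\ref{OKA} shows that
$$X_s=M^s\cup\{\psi=0,\ |g|\le s\}\cup M^{-s}$$
is a topological $3$-sphere that meets $\widehat S$ only in $S$. The connected set $\C^2\setminus\oli D$ lies outside $X_s$, so near $S$ the domain $D$ lies inside $X_s$. The part of $\widehat S$ outside $X_s$ is therefore open and closed in $\widehat S$ and disjoint from $S$. By the local maximum principle it is empty. Any point off the ball $M$ can be joined to infinity in $\C^2\setminus M$, so it lies outside $X_s$ for small $s$. Hence $\widehat S\subset M$.

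Conversely, every compact Levi flat hypersurface $M'\subset\oli D$ with boundary $S$ lies in $\widehat S$, by the maximum principle along its leaves. Thus $M=\widehat S$. Moreover $M'\setminus S$ is open and closed in the connected set $M\setminus S$, so $M'=M$.
\end{proof}

\section{The case of graph}

In this section $(z,u+iv)$ are the standard coordinates of $\C^2$. Let $\O\subset\C_z\times\R_u$ be a bounded domain such that $\bd\O$ is a sphere of class $C^3$ and $\O\times i\R_v$ is strongly pseudoconvex. For example, $\O$ may be strongly convex.

\begin{corol}\label{GRAPH}
For every $\varphi\in C^3(\bd\O)$ there is a unique function $f\in C(\oli\O)\cap C^2(\O)$ with Levi flat graph and $f|_{\bd\O}=\varphi$. It belongs to $C^{1,\g}(\oli\O)$ for some $\g>0$.
\end{corol}

\begin{proof}
Close off the cylinder far from the graph $S$ of $\varphi$, to obtain a bounded strongly pseudoconvex domain $D$. Let $M$ be given by Theorem~\ref{MAIN}. The field $\p_v$ is tangent to $\bd D$ and transversal to $S$. Hence, for a suitable sign of $\o$, we have $\Im\o(\p_v)\ge c$ on the boundary of each regular leaf. This function is harmonic, so the same bound holds on the leaf. By density, $M$ is everywhere transversal to $\p_v$. The projection $M\to\oli\O$ is then a covering that is injective on the boundary, so $M$ is a graph. Any other solution has its graph in $\widehat S=M$, by the maximum principle.
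\end{proof}

At elliptic points of a smooth sphere, the filling is smooth up to the boundary \cite{KW}. This fails at hyperbolic points.

\begin{propos}\label{SHARP}
Let $\O=\{|z|^2+(u-1)^2<1\}$. For every $\beta>0$ there is $\varphi\in C^\infty(\bd\O)$ such that $f\notin C^{1,\beta}(\oli\O)$.
\end{propos}

\begin{proof}
Let $\lambda>1$ and $w_1=u_1+iv_1=2w+\lambda z^2$. Choose $\varphi$ so that $v_1\ge0$ on $S$, with equality exactly on a small closed neighbourhood of $0$. Near $0$ the sphere is
$$w_1=F(z)=|z|^2+\lambda\Re z^2+O(|z|^4),$$
with $F$ real. So $(z,w_1)$ are flat coordinates at $0$, up to terms of higher order that do not affect the estimates. The set $\{Q<0\}$ consists of two sectors of opening $\alpha=\arccos(1/\lambda)$ around the imaginary axis.

We have $v_1>0$ on $M\setminus S$. Otherwise $w_1$ would be a real constant $t$ on some leaf. That leaf would lie near $0$ and project onto a relatively compact component of $\{F<t\}$. This is impossible, because $F$ is strictly concave in $\Im z$.

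Fix $\alpha'<\alpha$ and put $k=\pi/\alpha'$. For small $r$, consider the leaf through the point of $M$ with $z=ir$ and $u_1=0$. By \eqref{FLAT} and Lemma~\ref{BLOW}, it is a graph $w_1=\phi(z)$ with $|\phi'|\le C|z|^{1+2\g}$ as long as $\psi\approx|z|^2$. By continuation, it contains a graph with $|\phi|\le C|z|^{2+2\g}$ over
$$\{r\le|z|\le r_0,\ |\arg z-\pi/2|\le\alpha'/2\},$$
where $r_0$ does not depend on $r$. Over the outer arc this graph lies in a fixed compact subset of $M\setminus S$, so $\Im\phi\ge c$ there. Compare $\Im\phi$ with the harmonic function $\Re(\zeta^k-r^{2k}\zeta^{-k})$, where $\zeta=-iz$. We obtain
$$\Im\phi(2ir)\ge cr^k .$$

On $M$, the function $v_1$ is given by $f_1=2f+\lambda\Im z^2$. It vanishes on $\bd\O$ near $0$, and $\nabla f_1(0)=0$ by \eqref{FLAT}. The point over $z=2ir$ is at distance $O(r)$ from $0$ and $O(r^2)$ from $\bd\O$. So $f\in C^{1,\beta}(\oli\O)$ would imply $\Im\phi(2ir)\le Cr^{2+\beta}$, and hence $\beta\le\pi/\alpha-2$. This bound tends to $0$ as $\lambda\to\infty$.
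\end{proof}

\begin{thebibliography}{FHYZ}
\bibitem[Be]{Be} E. Bedford, {\it Levi flat hypersurfaces in $\C^2$ with prescribed boundary: stability}, Ann. Scuola Norm. Sup. Pisa (4) {\bf 9} (1982), 529--570.
\bibitem[BG]{BG} E. Bedford and B. Gaveau, {\it Envelopes of holomorphy of certain $2$-spheres in $\C^2$}, Amer. J. Math. {\bf 105} (1983), 975--1009.
\bibitem[BK]{BK} E. Bedford and W. Klingenberg, {\it On the envelope of holomorphy of a $2$-sphere in $\C^2$}, J. Amer. Math. Soc. {\bf 4} (1991), 623--646.
\bibitem[Bi]{Bi} E. Bishop, {\it Differentiable manifolds in complex Euclidean space}, Duke Math. J. {\bf 32} (1965), 1--21.
\bibitem[Ch1]{Ch1} E. M. Chirka, {\it Regularity of the boundaries of analytic sets}, Mat. Sb. {\bf 117} (1982), 291--336.
\bibitem[Ch2]{Ch2} E. M. Chirka, {\it Complex analytic sets}, Kluwer, 1989.
\bibitem[ChS]{ChS} E. M. Chirka and N. V. Shcherbina, {\it Pseudoconvexity of rigid domains and foliations of hulls of graphs}, Ann. Scuola Norm. Sup. Pisa (4) {\bf 22} (1995), 707--735.
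\bibitem[DTZ]{DTZ} P. Dolbeault, G. Tomassini and D. Zaitsev, {\it Boundary problem for Levi flat graphs}, Indiana Univ. Math. J. {\bf 60} (2011), 161--170.
\bibitem[DG]{DG} J. Duval and D. Gayet, {\it Riemann surfaces and totally real tori}, arXiv:0910.2139.
\bibitem[El]{El} Y. Eliashberg, {\it Filling by holomorphic discs and its applications}, London Math. Soc. Lecture Note Ser. {\bf 151} (1990), 45--67.
\bibitem[FHYZ]{FHYZ} H. Fang, X. Huang, W. Yin and Z. Zhou, {\it Bounding smooth Levi-flat hypersurfaces in a Stein manifold}, arXiv:2409.08470.
\bibitem[Fo]{Fo} F. Forstneri\v c, {\it Analytic disks with boundaries in a maximal real submanifold of $\C^2$}, Ann. Inst. Fourier {\bf 37} (1987), 1--44.
\bibitem[GS]{GS} H. Gaussier and A. Sukhov, {\it Levi-flat filling of real two-spheres in symplectic manifolds (II)}, Ann. Fac. Sci. Toulouse {\bf 21} (2012), 783--816.
\bibitem[Gr]{Gr} M. Gromov, {\it Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. {\bf 82} (1985), 307--347.
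\bibitem[IS]{IS} S. Ivashkovich and A. Sukhov, {\it Schwarz reflection principle, boundary regularity and compactness for $J$-complex curves}, Ann. Inst. Fourier {\bf 60} (2010), 1489--1513.
\bibitem[KW]{KW} C. E. Kenig and S. M. Webster, {\it The local hull of holomorphy of a surface in the space of two complex variables}, Invent. Math. {\bf 67} (1982), 1--21.
\bibitem[Kr]{Kr} N. G. Kruzhilin, {\it Two-dimensional spheres in the boundaries of strictly pseudoconvex domains in $\C^2$}, Math. USSR-Izv. {\bf 39} (1992), 1151--1187.
\bibitem[Mi]{Mi} J. Milnor, {\it Singular points of complex hypersurfaces}, Princeton Univ. Press, 1968.
\bibitem[Sh1]{Sh1} N. V. Shcherbina, {\it On the polynomial hull of a graph}, Indiana Univ. Math. J. {\bf 42} (1993), 477--503.
\bibitem[Sh2]{Sh2} N. V. Shcherbina, {\it On the set of complex points of a $2$-sphere}, Ann. Scuola Norm. Sup. Pisa (5) {\bf 8} (2009), 73--87.
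\bibitem[ST]{ST} Z. Slodkowski and G. Tomassini, {\it Weak solutions for the Levi equation and envelope of holomorphy}, J. Funct. Anal. {\bf 101} (1991), 392--407.
\bibitem[St]{St} E. L. Stout, {\it Polynomial convexity}, Birkh\"auser, 2007.
\end{thebibliography}

\end{document}
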